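# Feng-Rao decoding of dual BCH codes and of character values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the duals of binary primitive BCH codes can be decoded in deterministic polynomial time up to half the Carlitz-Uchiyama bound, for all parameters for which that bound is positive. The proof obtains the bound as a count of well-behaving pairs, which makes majority voting applicable. By letting several systems of well-behaving pairs share one syndrome matrix, we also list decode these codes from a fraction $1/2-\varepsilon$ of errors when the length $q$ is large and the degree is at most $q^{\varepsilon^2/10}$. Finally, for any odd $q$ we recover a monic squarefree polynomial of degree at most $d$ from its quadratic character values in the presence of $q/4-5d\sqrt q$ errors. For both problems the best earlier algorithms, due to Kopparty, correct a fraction of errors below $1/8$.

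## 1. Introduction

The standard estimate for the minimum distance of the dual of a BCH code goes back to Carlitz and Uchiyama [4]. Let $q=2^m$, and for $g\in\mathbb F_q[X]$ let $\operatorname{tr}(g)$ be the binary word $(\operatorname{Tr}g(x))_{x\in\mathbb F_q}$, where $\operatorname{Tr}$ is the absolute trace. For odd $d$ with $d-1<\sqrt q$, the code
$$C_d=\{\operatorname{tr}(g)\mid \deg g\le d\}$$
is the dual of the extended narrow-sense primitive BCH code of designed distance $d+2$. Its dimension is $1+m(d+1)/2$, and by [4] its minimum distance is at least
$$\delta=\frac q2-\frac{d-1}{2}\sqrt q. \tag{1}$$
The dual of the non-extended code is obtained by shortening at $x=0$.

The bound (1) is a consequence of Weil's theorem on curves and, unlike the BCH bound, it did not come with a decoder. Exhaustive search takes polynomial time only for constant $d$. One may decode in a Reed-Solomon or Reed-Muller supercode, but this corrects only $O(q/d)$ errors, even if Reed-Muller list decoding [8] is used.

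Kopparty [10] recently gave the first polynomial time decoder that handles a constant fraction of errors when the dimension is a power of $q$. He combines Stepanov's method [13] with the Berlekamp-Welch algorithm and corrects $(1/8-\varepsilon)q$ errors when $d$ is at most a small multiple of $\varepsilon\sqrt q$. He obtains the same radius for the multiplicative analogue, which is to recover a polynomial from the values of its quadratic character. To our knowledge these are the best results so far. They leave open whether half the bound (1) can be reached, and whether efficient list decoding beyond it is possible.

For algebraic geometric codes a similar gap was closed by the majority voting of Feng and Rao [6] and Duursma [5]. Geil, Matsumoto and Ruano [7] showed that voting applies to any linear code whose distance can be bounded by following leading terms of products, in the manner of Andersen and Geil [1]. Their idea is to pass to the dual basis in reverse order, which turns statements about leading terms into statements about syndromes. We apply this idea to Weil's bound and obtain three results.

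Firstly, we decode $C_d$ from any number of errors below $\delta/2$, for all $m$ and $d$ as above (Theorem 7). Secondly, we find all codewords within distance $(1/2-\varepsilon)q$ of a received word when $d\le q^{\varepsilon^2/10}$ and $q$ is large (Theorem 11). Voting has been used for list decoding before [12], but without a polynomial bound on the number of branches. We control the branches by choosing the ordered basis after seeing the competing candidates. Thirdly, for the quadratic character we correct $q/4-5d\sqrt q$ errors (Theorem 15), and the fraction $1/4$ is best possible. All three algorithms are deterministic, and their running times are bounded by a fixed polynomial in $q$.

Some of the tools are borrowed. The use of high derivatives and of expansions in powers of $X^q-X$ is due to Stepanov and, in decoding, to Kopparty. The order sequences in Section 6 are those of Stöhr and Voloch [14]. Distance bounds for dual BCH codes based on patterns of zeros were studied in [2].

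Section 2 gives the form of majority voting that we need. Section 3 constructs the well-behaving pairs behind (1), and Section 4 derives the unique decoder. List decoding is treated in Section 5 and the quadratic character in Section 6.

## 2. The matrix formulation

A word is a function $\mathbb F_q\to\mathbb F_q$. We write $*$ for the componentwise product, $\cdot$ for the inner product and $w_H$ for the Hamming weight.

Let $u_1,\dots,u_N$ and $h_1,\dots,h_N$ be words such that $u_i\cdot h_j$ is $1$ for $i+j=N+1$ and $0$ otherwise. The correspondence in [7] rests on the two ways of reading the matrix with entries
$$(v*u_i)\cdot h_j=(u_i*h_j)\cdot v. \tag{2}$$
On the left, row $i$ lists coefficients of $v*u_i$, the highest first. On the right, the entries are syndromes of $v$, and the rank is visibly at most $w_H(v)$. Information on leading terms therefore prescribes the upper left part of a syndrome matrix. We now recall how such information is used, following the treatment by discrepancies in [9, Sec. 6.3].

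**Definition 1.** For an $N\times N$ matrix $S$, let $S(i,j)$ consist of the first $i$ rows and $j$ columns. The position $(i,j)$ is a *discrepancy* of $S$ if
$$\operatorname{rk}S(i,j)-\operatorname{rk}S(i-1,j)-\operatorname{rk}S(i,j-1)+\operatorname{rk}S(i-1,j-1)=1.$$
A *staircase* is a set $Z$ of positions that is closed downwards in the componentwise order. By $\operatorname{rk}_ZS$ we denote the number of discrepancies of $S$ in $Z$.

Gaussian elimination gives $S=L\Pi U$, where $L$ and $U$ are invertible lower and upper triangular matrices and $\Pi$ is a zero-one matrix with at most one $1$ in each row and column. As $S(i,j)=L(i,i)\Pi(i,j)U(j,j)$, the discrepancies are the positions of the ones in $\Pi$. Hence they lie in distinct rows and columns, they can be found in polynomial time, and $\operatorname{rk}_ZS\le\operatorname{rk}S$. The discrepancies in a staircase depend only on the entries in that staircase.

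**Definition 2.** Let $Z$ be a staircase and $P$ a set of maximal elements of $Z$. A matrix is *well-behaving* for $(Z,P)$ if it is zero on $Z\setminus P$ and non-zero at every position of $P$.

**Lemma 3.** *Let $\Delta$ be the set of discrepancies of $S$ in $Z$. Let $b$ be the number of positions in $P$ whose row or column contains an element of $\Delta$. Every $A$ that is well-behaving for $(Z,P)$ satisfies*
$$\operatorname{rk}_Z(S-A)\ \ge\ |\Delta\setminus P|+|P|-b\ \ge\ |P|-\operatorname{rk}_ZS.$$

*Proof.* The matrices $S$ and $S-A$ agree on the staircase $Z\setminus P$, so the elements of $\Delta\setminus P$ are discrepancies of $S-A$.

Let $(i,j)$ be one of the $|P|-b$ positions of $P$ not counted by $b$. The last row and column of $\Pi(i,j)$ are zero, so the four ranks in Definition 1 are equal. Subtracting $A$ changes only the corner entry of $S(i,j)$. Since $L$ and $U$ are triangular, this amounts to making the corner entry of $\Pi(i,j)$ non-zero. The first of the four ranks grows by one and the others are unchanged. Thus $(i,j)$ is a discrepancy of $S-A$, which proves the first inequality.

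The elements of $P$ lie in distinct rows and columns. Hence $b\le2|\Delta\setminus P|+|\Delta\cap P|$, which proves the second. ∎

The middle expression in Lemma 3 can be computed without knowing $A$. This will be essential in Section 5.

## 3. The Carlitz-Uchiyama bound as a Feng-Rao bound

We shall use a version of (2) in which the entries of $u_i$ and $h_j$ are truncated power series. Write $[T^\kappa]$ for the coefficient of $T^\kappa$, which is zero for $\kappa<0$, and put $\Lambda=X-X^q$. Every $f\in\mathbb F_q[X]$ has a unique expansion $f=\sum_kf_k\Lambda^k$ with $\deg f_k<q$. The following lemma holds for every prime power $q$.

**Lemma 4.** *For $0\le\kappa<q$ we have*
$$\sum_{x\in\mathbb F_q}[T^\kappa]f(x+T)=-[X^{q-1}]f_\kappa .$$
*In particular the sum is zero if $\deg f<q(\kappa+1)-1$.*

*Proof.* Since $\Lambda(x+T)\equiv T\pmod{T^q}$, the summand equals $\sum_{k\le\kappa}[T^{\kappa-k}]f_k(x+T)$. The terms with $k<\kappa$ are polynomials in $x$ of degree at most $q-2$, so they sum to zero over $\mathbb F_q$. The remaining term gives $\sum_xf_\kappa(x)=-[X^{q-1}]f_\kappa$. ∎

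Until the end of Section 5 we have $q=2^m$. Write $d=2\gamma+1$, so that $2\gamma<\sqrt q$. For a word $v$ and $\alpha\ge0$ define the syndrome
$$s_v(\alpha,\kappa)=\sum_{x\in\mathbb F_q}v(x)\,[T^\kappa](x+T)^\alpha .$$

**Lemma 5.** *Let $c=\operatorname{tr}(g)$ with $g=\sum_{j\le d}g_jX^j$. Assume $\gamma\le\kappa<q$ and $\alpha+2\gamma\kappa\le q-2$.*

1. *If $\kappa>\gamma$ or $\alpha<q/2-1$, then $s_c(\alpha,\kappa)=0$.*
2. *If $\kappa=\gamma$ and $\alpha=q/2-1$, then $s_c(\alpha,\kappa)=g_d^{q/2}$.*

*Proof.* Put $G=\sum_{i<m}g^{2^i}$. Then $c(x)=G(x)=G(x+T)+W(x,T)$, where
$$W(X,T)=\sum_{i<m}\bigl(g(X+T)+g(X)\bigr)^{2^i}.$$
Each monomial $X^aT^k$ of $g(X+T)+g(X)$ has $k\ge1$ and $a\le2\gamma$. Therefore each monomial $X^aT^k$ of $W$ has $a\le2\gamma k$. It follows that $[T^\kappa]\bigl((X+T)^\alpha W(X,T)\bigr)$ has degree at most $\alpha+2\gamma\kappa\le q-2$ and sums to zero over $\mathbb F_q$. Hence
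$$s_c(\alpha,\kappa)=\sum_x[T^\kappa]f(x+T),\qquad f=X^\alpha G.$$

We have $\deg f\le\alpha+\gamma q+q/2$. In case 1 this number is less than $q(\kappa+1)-1$. In case 2 it equals $q(\kappa+1)-1$, and the corresponding coefficient of $f$ is $g_d^{q/2}$. Lemma 4 gives both claims. ∎

**Proposition 6.** *Let $M$ be an even integer with $\max\{2,2\gamma\}\le M\le q$. There is a linear map $v\mapsto S(v)$ from words to $N\times N$ matrices, computable in polynomial time, such that:*

1. $\operatorname{rk}S(v)\le M\,w_H(v)$.
2. *For $\deg g\le d$, the matrix $S(\operatorname{tr}(g))$ is zero above the antidiagonal, and all its antidiagonal entries equal $g_d^{q/2}$.*
3. $N/M\ge\frac12\bigl(q-\gamma(M+q/M)\bigr)$.

*Proof.* Put $n=M/2-\gamma$. Let $I$ be the set of integer pairs $(k,a)$ with
$$0\le k<M-\gamma,\qquad 0\le a<q/2,\qquad 0\le a-2\gamma(k-n)<q/2-2\gamma^2, \tag{3}$$
and let $N=|I|$. Index the rows by $I$ in increasing lexicographic order and the columns by $I$ in decreasing order. In row $(k,a)$ and column $(k',a')$ we place
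$$\sum_xv(x)\,[T^{M-1}]\Bigl(T^k(x+T)^a\cdot T^{M-\gamma-1-k'}(x+T)^{q/2-1-a'}\Bigr).$$
The contribution of each $x$ factors through the $M$-dimensional space $\mathbb F_q[T]/(T^M)$. This proves 1.

The displayed entry is $s_v(\alpha,\kappa)$ with $\alpha=q/2-1+a-a'$ and $\kappa=\gamma+k'-k$. The last condition in (3) gives
$$\alpha+2\gamma\kappa=q/2-1+2\gamma^2+(a-2\gamma k)-(a'-2\gamma k')\le q-2.$$
On or above the antidiagonal we have $(k,a)\le(k',a')$, and so $\gamma\le\kappa<M$. Strict inequality of the pairs is case 1 of Lemma 5, and equality is case 2. This proves 2.

For each $k$, the last condition in (3) allows $q/2-2\gamma^2$ values of $a$. At most $2\gamma\max\{n-k,0\}$ of them are negative, and at most $2\gamma\max\{k-n-\gamma,0\}$ of them are $q/2$ or larger. Summed over $0\le k<2n+\gamma$, these losses total at most $\gamma n(n+1)+\gamma n(n-1)$. Thus
$$N\ge(M-\gamma)(q/2-2\gamma^2)-2\gamma(M/2-\gamma)^2=\tfrac12\bigl(Mq-\gamma q-\gamma M^2\bigr).\qquad∎$$

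If $g_d\ne0$, the matrix in part 2 is invertible, so $w_H(\operatorname{tr}(g))\ge N/M$. For even $m$ the choice $M=\sqrt q$ gives exactly (1).

**Example 1.** Let $q=16$, $d=3$ and $M=4$. For $k=0,1,2$, the conditions (3) allow $0\le a\le3$, $0\le a\le5$ and $2\le a\le7$, respectively. Hence $N=16$ and $N/M=4$, which is the minimum distance of the $[16,9,4]$ code $C_3$.

## 4. Decoding up to half the bound

Call $g$ *reduced* if all its non-constant terms have odd degree. Since $\operatorname{Tr}(y^2)=\operatorname{Tr}(y)$, every word of $C_d$ is $\operatorname{tr}(g)$ for a reduced $g$ of degree at most $d$.

**Theorem 7.** *Let $q=2^m$, let $d$ be odd with $d-1<\sqrt q$, and let $\delta$ be as in (1). There is a deterministic algorithm, with running time polynomial in $q$, that decodes $C_d$ from any $t<\delta/2$ errors.*

*Proof.* Let $M$ be an even integer nearest to $\sqrt q$. It satisfies the hypothesis of Proposition 6, and
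$$\gamma(M+q/M)=2\gamma\sqrt q+\gamma(M-\sqrt q)^2/M\le2\gamma\sqrt q+\tfrac12 .$$
Thus $N/M\ge\delta-1/4$.

Let $r=\operatorname{tr}(g)+e$ with $g$ reduced and $w_H(e)=t$. Assume first that $2t<\delta-1/4$, so that $Mt<N/2$. Let $P$ be the antidiagonal and $Z$ the set of positions on or above it. For each $s\in\mathbb F_q$ compute
$$\varrho(s)=\operatorname{rk}_ZS\bigl(r-\operatorname{tr}(sX^d)\bigr).$$
For $s=g_d$ the matrix agrees with $S(e)$ on $Z$, so $\varrho(g_d)\le Mt<N/2$. For any other $s$ the matrix differs from that one by a matrix that is well-behaving for $(Z,P)$. Lemma 3 then gives $\varrho(s)\ge N-Mt>N/2$. This identifies $g_d$.

Subtract $\operatorname{tr}(g_dX^d)$ and repeat for the degrees $d-2,\dots,1$ with the same $M$. The estimate in Proposition 6 only improves as $\gamma$ decreases. What remains is a constant word with fewer than $q/2$ errors, and the constant is its most frequent symbol.

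Now let $t<\delta/2$ be arbitrary. If $r\in C_d$, output $r$. Otherwise run the above procedure on each of the $q$ binary words at distance one from $r$, abandoning any run in which some step does not identify a unique coefficient. One of these words has $t-1$ errors, and $2(t-1)<\delta-1/4$, so that run returns $\operatorname{tr}(g)$. By (1) it is the only codeword at distance less than $\delta/2$ from $r$, and we can recognize it. ∎

Minimizing $\varrho(s)$ is the Feng-Rao vote. An antidiagonal position whose row and column have no discrepancy above the antidiagonal fails to be a discrepancy for exactly one $s$, and it votes for that value.

**Example 2.** For $q=2^{16}$ and $d=65$ the code has dimension $529$, and $\delta=24576$. Theorem 7 corrects $12287$ errors, whereas $q/8=8192$.

## 5. List decoding

In Lemma 3 one discrepancy can remove two positions of $P$, one through its row and one through its column. This is why the radius is halved. We shall give $k$ competing candidates their own sets $P_1,\dots,P_k$ in a single matrix of order close to $q$. Each set occupies half of the rows and half of the columns, and these halves are independent. On average a discrepancy then removes only about one position, and it also contributes one to the rank.

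Fix $k\ge1$, put $h=\lfloor m/(2k)\rfloor$ and $B=2^{h-k}$, and assume $4kd<B$. Let
$$s_1X^{d_1},\dots,s_kX^{d_k},\qquad d\ge d_1\ge\dots\ge d_k\ge3, \tag{4}$$
be terms of odd degree that are linearly independent over $\mathbb F_2$. We say that a codeword has *type $j$* if it is $\operatorname{tr}(g)$ for a reduced $g$ with leading term $s_jX^{d_j}$.

Choose integers $p_i$ with $(2i-1)h\le p_i<(2i-1)h+k$ such that, for each class $J$ of indices with a common value of $d_j$, the matrix
$$\bigl(s_j^{2^{p_i}}\bigr)_{i,j\in J} \tag{5}$$
is invertible. This can be done greedily. Indeed, the $s_j$ with $j\in J$ are independent over $\mathbb F_2$, so their Moore determinant is non-zero [11, Lemma 3.51]. Hence the vectors $(s_j^{2^p})_{j\in J}$ for any $|J|$ consecutive values of $p$ span $\mathbb F_q^J$.

Cut the $m$ binary digits of an exponent $0\le n<q$ into $2k$ blocks, beginning at the positions
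$$0,\ p_1,\ 2h,\ p_2,\ 4h,\ \dots,\ (2k-2)h,\ p_k .$$
Call the values of the blocks $a_1,b_1,\dots,a_k,b_k$, starting from the least significant. The *size* of a block is the number $Q$ of its possible values. Every size is a power of two and is at least $B$.

Let $\mathcal N$ be the set of exponents that satisfy, for every $i$,
$$a_i<Q-2d,\qquad b_i=\beta_i+\sigma_id_i\ \text{ with }\sigma_i\in\{0,1\},\ \beta_i\text{ even},\ 0\le\beta_i<Q-2d,$$
where $Q$ is the size of the block in question. Note that $\sigma_i$ is the parity of $b_i$. Each block takes $Q-2d$ values, all of them less than $Q-d$. Thus
$$N=|\mathcal N|\ge(1-4kd/B)\,q. \tag{6}$$

The words $x^n$ with $0\le n<q$ form a basis for the space of all words. Let $V$ be the span of those with $n\in\mathcal N$. For a word $v$, let $\mu_v:V\to V$ be multiplication by $v$ followed by deletion of the monomials outside $\mathcal N$. Then $\mu_v$ is linear in $v$, and $\operatorname{rk}\mu_v\le w_H(v)$.

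Put $\Omega=2dq$ and give $x^n$ the weight
$$w(n)=\sum_{i=1}^k\bigl(\sigma_i(\Omega-d_i^2)+2d_ib_i\bigr).$$
Let $\xi_i:V\to V$ add $d_i$ to $b_i$ when $\sigma_i=0$, and send the monomial to zero when $\sigma_i=1$. This operator raises weights by exactly $\omega_i=\Omega+d_i^2$. Finally put
$$\ell_j=\sum_{i:\,d_i=d_j}s_j^{2^{p_i}}\xi_i .$$

**Lemma 8.** *If $c$ has type $j$ and $n\in\mathcal N$, then $(\mu_c-\ell_j)x^n$ is a combination of monomials of weight less than $w(n)+\omega_j$.*

*Proof.* Apart from a constant, which does not change weights, $c$ is the sum of the terms $g_e^{2^l}x^{e2^l}$ with $e\le d_j$ odd and $0\le l<m$.

Multiplication by $x^{e2^l}$ adds at most $eQ/2$ to the block containing position $l$, where $Q$ is the size of that block. The carry to the next block is therefore at most $(e+1)/2<d_j$. Here the last block is followed by the first, because $x^q=x$. By the definition of $\mathcal N$ the carry goes no further. There are three cases.

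- If $l$ lies in block $a_i$, then $b_i$ increases by less than $d_j$.
- If $l=p_i$, then $b_i$ increases by $e$ and nothing else changes.
- If $l$ lies in block $b_i$ and $l>p_i$, then the parity of $b_i$ is unchanged.

In each case the blocks $b_{i'}$ with $i'\ne i$ are unchanged.

Unless $b_i$ passes from even to odd, the weight increases by less than $2dq=\Omega$. If it does pass from even to odd, we are in one of the first two cases, and $b_i$ increases by some $\theta$ with $1\le\theta\le d_j$. The weight then increases by
$$\Omega-d_i^2+2d_i\theta=\Omega+\theta^2-(\theta-d_i)^2\le\omega_j .$$
Equality holds exactly when $\theta=d_i=d_j$, which forces $l=p_i$ and $e=d_j$. These contributions add up to $\ell_jx^n$. ∎

**Proposition 9.** *Given a word $v$ and the terms (4), one can find in polynomial time an index $j$ such that every codeword $c$ of type $j$ satisfies*
$$w_H(v-c)\ge N\Bigl(\frac12-\frac1{\sqrt k}-\frac1k\Bigr).$$

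*Proof.* The operators $\xi_i$ commute and have square zero. As the characteristic is two, the same holds for the $\ell_j$. By (5) the two families have the same linear span. Hence the $N$ vectors
$$u=\ell_1^{\tau_1}\cdots\ell_k^{\tau_k}x^z,\qquad\tau\in\{0,1\}^k,\quad z\in\mathcal N\text{ with }\sigma_1=\dots=\sigma_k=0,$$
span $V$ and so form a basis. The vector $u$ is homogeneous of weight $w(u)=w(z)+\sum_j\tau_j\omega_j$.

Order this basis lexicographically by the pairwise distinct keys
$$K(u)=\Bigl(w(u),\ \sum_j\tau_j2^{-j},\ z\Bigr).$$
If $\tau_j(u)=1$, then $\ell_ju=0$. Otherwise $\ell_ju$ is a basis vector with key $K(u)+K_j$, where $K_j=(\omega_j,2^{-j},0)$. We have $K_1>\dots>K_k$.

As in (2), let $S(v)$ have its rows indexed by the basis in increasing order and its columns by the basis in decreasing order. Its entry at $(u,u')$ is the coefficient of $u'$ in $\mu_vu$. Put
$$P_j=\{(u,\ell_ju)\mid\tau_j(u)=0\},\qquad Z_j=P_j\cup\{(u,u')\mid K(u')-K(u)>K_j\}.$$
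Then $Z_1\subseteq\dots\subseteq Z_k$ are staircases, $P_j$ consists of $N/2$ maximal elements of $Z_j$, and the $P_j$ are pairwise disjoint. By Lemma 8, the matrix $S(c)$ is well-behaving for $(Z_j,P_j)$ whenever $c$ has type $j$.

Let $\Delta_j$ be the set of discrepancies of $S(v)$ in $Z_j$, and write $\eta_j(u)=(-1)^{\tau_j(u)}$. Row $u$ meets $P_j$ exactly when $\eta_j(u)=1$, and column $u'$ meets $P_j$ exactly when $\eta_j(u')=-1$. The number $b$ in Lemma 3 is therefore at most
$$\sum_{(u,u')\in\Delta_j}\Bigl(\frac{1+\eta_j(u)}2+\frac{1-\eta_j(u')}2\Bigr).$$
Consequently every $c$ of type $j$ satisfies
$$w_H(v-c)\ge\operatorname{rk}S(v-c)\ge\lambda_j,$$
where
$$\lambda_j=\frac N2-|\Delta_j\cap P_j|-\frac12\sum_{(u,u')\in\Delta_j}\bigl(\eta_j(u)-\eta_j(u')\bigr).$$
We compute these numbers and return an index that maximizes $\lambda_j$. It remains to bound their average.

There are at most $N$ discrepancies, so $\sum_j|\Delta_j\cap P_j|\le N$. Define
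$$F^\pm(u)=\max_{1\le i\le k+1}\ \sum_{j=i}^k\pm\eta_j(u)\ \ge0 .$$
A given discrepancy $(u,u')$ belongs to $\Delta_j$ for a final segment of indices $j$. Its total contribution to the sums $\sum(\eta_j(u)-\eta_j(u'))$ is thus at most $F^+(u)+F^-(u')$.

For uniformly random $u$, the $\eta_j(u)$ are independent uniform signs. So each of $F^+$ and $F^-$ is the maximum of a simple random walk of length $k$. If $Y$ is the endpoint of the walk, the reflection principle gives $\Pr[F^\pm\ge a]\le\Pr[|Y|\ge a]$ for every integer $a\ge1$. Hence $F^\pm$ has mean at most $\mathbb E|Y|\le\sqrt k$.

Since the discrepancies lie in distinct rows and columns, we conclude that
$$\sum_j\lambda_j\ge kN/2-N-N\sqrt k.\qquad∎$$

The next lemma supplies the independent terms (4).

**Lemma 10.** *Every non-empty finite set $\mathcal L\subset\mathbb F_q[X]$ contains an $f_0$ such that the leading terms of the non-zero differences $f-f_0$, $f\in\mathcal L$, span an $\mathbb F_2$-space of dimension at least $\log_2|\mathcal L|$.*

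*Proof.* We use induction on $|\mathcal L|$, the case of one element being trivial. Let $e$ be the highest degree in which the members differ, and suppose that $y\ge2$ different coefficients occur there. Apply the induction hypothesis to a largest subset with a common coefficient at $X^e$. This gives $f_0$ and at least $\log_2(|\mathcal L|/y)$ independent leading terms of degree less than $e$. The other members give $y-1$ distinct non-zero leading terms of degree $e$, and these span a space of dimension at least $\log_2y$. ∎

**Theorem 11.** *There are an absolute constant $c_0$ and a deterministic algorithm with the following property. Let $0<\varepsilon<1/2$, let $q=2^m$ with $m\ge c_0\varepsilon^{-4}$, and let $d\le q^{\varepsilon^2/10}$ be odd. Given $r\in\mathbb F_2^q$, the algorithm lists all words of $C_d$ within distance $(1/2-\varepsilon)q$ of $r$. Its running time is bounded by a polynomial in $q$ that does not depend on $\varepsilon$ or $d$.*

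*Proof.* Take $k=\lceil4/\varepsilon^2\rceil\le4.25/\varepsilon^2$. Then
$$\log_2(B/d)\ge m\varepsilon^2\Bigl(\frac1{8.5}-\frac1{10}\Bigr)-k-1.$$
For a suitable $c_0$ this gives $4kd/B\le\varepsilon/2$, and also $2^k\le q$. By (6), the bound in Proposition 9 is at least
$$\Bigl(1-\frac\varepsilon2\Bigr)\Bigl(\frac12-\frac{5\varepsilon}8\Bigr)q>\Bigl(\frac12-\varepsilon\Bigr)q .$$

Call a reduced $g$ of degree at most $d$ *close* if $\operatorname{tr}(g)$ is within distance $(1/2-\varepsilon)q$ of $r$. For $e=d,d-2,\dots,3$ we construct a set $\mathcal L$ of fewer than $2^k$ polynomials that contains the truncation $\sum_{i\ge e}g_iX^i$ of every close $g$. We start from $\{0\}$. At stage $e$, replace each member $f$ by the $q$ polynomials $f+sX^e$. Then repeat the following step as long as $|\mathcal L|\ge2^k$.

Use Lemma 10 to find $f_0,f_1,\dots,f_k\in\mathcal L$ such that the leading terms of the $f_j-f_0$ satisfy (4). Apply Proposition 9 to $v=r-\operatorname{tr}(f_0)$, and delete $f_j$ for the index $j$ that is returned.

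If $g$ has truncation $f_j$, then $\operatorname{tr}(g-f_0)$ has type $j$, and so $g$ is not close. The deletion therefore loses no close polynomial. Each stage has at most $q2^k\le q^2$ deletions.

After the last stage, try all linear and constant terms for every member of $\mathcal L$, and output the resulting codewords that lie within the radius. ∎

**Remark 12.** By (1) and the Johnson bound, the lists at this radius have size $O(\varepsilon^{-2})$ for all $d$ up to a small multiple of $\varepsilon^2\sqrt q$. Theorem 11 does not cover this whole range, because the construction needs $2k$ disjoint blocks of more than $\log_2d$ digits each.

## 6. The quadratic character

Now let $q$ be any odd prime power, put $n=(q-1)/2$, and let $\chi(x)=x^n$. The words $\chi\circ g$ do not form a linear code, so we shall vote on the roots of $g$ instead of on its coefficients.

Let $d\ge1$, let $g$ be monic and squarefree of degree at most $d$, and suppose that $r:\mathbb F_q\to\{0,\pm1\}$ differs from $\chi\circ g$ in at most $t$ places, where
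$$0\le t\le q/4-5d\sqrt q. \tag{7}$$
In particular $\sqrt q\ge20d$. Replace the zeros of $r$ by ones. Put $c(x)=\chi(g(x))$ if $g(x)\ne0$, and $c(x)=r(x)$ otherwise. Then $r$ and $c$ take the values $\pm1$ and differ on a set $E$ of at most $t$ points.

Let $M$ be the largest even integer not exceeding $\sqrt q$, so that $0.9\sqrt q\le M\le\sqrt q$. We work in
$$R=\mathbb F_q[X]/(\Lambda^M)\cong\prod_{x\in\mathbb F_q}\mathbb F_q[T]/(T^M),$$
where $X=x+T$ and $\Lambda=T$ in the component at $x$. A word acts on $R$ by scaling the components. For $D\le q$ and $K\le M$ define the $DK$-dimensional space
$$\mathcal B(D,K)=\operatorname{span}\{X^a\Lambda^k\mid 0\le a<D,\ 0\le k<K\}.$$
Such spaces consist of what are called pseudopolynomials in [10].

The bilinear form
$$\langle f,f'\rangle=\sum_x[T^{M-1}](ff')(x+T)$$
is the orthogonal sum of non-degenerate forms on the components. By Lemma 4 it vanishes identically on $\mathcal B(q,M/2)$, and also on $\mathcal B(n,M)$. For a word $v$ put
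$$H_v=\{f\in\mathcal B(q,M/2)\mid vf\in\mathcal B(n,M)\}.$$
The decoder can compute $H_r$ by linear algebra.

Following Stepanov, consider $G=g^{n+M}$, which has degree at most $dq$. Put
$$\mathcal G=G\cdot\mathcal B(n-2dM,\ M/2-d).$$

**Lemma 13.** *We have $\mathcal G\subseteq H_c$ and $\dim H_c\le(n+dM)(M/2+d)$.*

*Proof.* Let $y=g(X-\Lambda)-g(X)$. We claim that in $R$
$$cG=\sum_{i<M}\binom{-n}{i}g^{M-i}y^i. \tag{8}$$
In every component $y$ is divisible by $T$. At a root $x$ of $g$ so is $g$, and both sides vanish. At any other $x$ we have $g(x)=g\cdot(1+y/g)$, and hence $c(x)=g^n(1+y/g)^n$. Since $c(x)^2=1$, this gives $c(x)g^n=(1+y/g)^{-n}$, and (8) follows.

The right side of (8) has total degree at most $dM$ in $X$ and $\Lambda$. Thus $cG\in\mathcal B(dM+1,M)$. Together with $\deg G\le dq$ this shows that $\mathcal G\subseteq H_c$.

Let $f\in H_c$. In $R$ we have $Gf=(cG)(cf)\in\mathcal B(n+dM,M)$. As a polynomial, $Gf$ has degree less than $q(M/2+d)\le qM$. By uniqueness of the expansion in powers of $\Lambda$, we get $Gf\in\mathcal B(n+dM,M/2+d)$. The map $f\mapsto Gf$ is injective on polynomials, which gives the bound. ∎

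**Lemma 14.** *Let $\mathcal G_0$ consist of the elements of $\mathcal G$ that vanish in all components indexed by $E$. Then $\mathcal G_0\subseteq H_r$ and $2\dim\mathcal G_0>\dim H_r$.*

*Proof.* If $f$ vanishes in the components indexed by $E$, then $rf=cf$. So $\mathcal G_0\subseteq H_r$, and restriction to $E$ has the same kernel on $H_r$ as on $H_c$. Let $\rho$ be the dimension of the restriction of $\mathcal G$ to $E$. The common kernel has dimension at most $\dim H_c-\rho$.

For $f\in H_r$ and $f'\in\mathcal G$ we have $\langle f,f'\rangle=0$ and $\langle rf,cf'\rangle=0$. The word $rc$ is $-1$ on $E$ and $1$ elsewhere, so subtracting shows that the restrictions of $f$ and $f'$ to $E$ are orthogonal. Hence the restriction of $H_r$ to $E$ has dimension at most $tM-\rho$, and
$$\dim H_r\le\dim H_c+tM-2\rho .$$

As $\dim\mathcal G_0=\dim\mathcal G-\rho$, it suffices to show that $tM<2\dim\mathcal G-\dim H_c$. By Lemma 13 and (7),
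$$\frac{2\dim\mathcal G-\dim H_c}{M}\ge\frac n2+3d^2-d\Bigl(\frac{3n}M+\frac{5M}2\Bigr)>\frac q4-5d\sqrt q\ge t.\qquad∎$$

**Theorem 15.** *Let $q$ be odd and $d\ge1$. There is a deterministic algorithm, with running time polynomial in $q$, that recovers any monic squarefree $g\in\mathbb F_q[X]$ of degree at most $d$ from a word that differs from $\chi\circ g$ in at most $q/4-5d\sqrt q$ places.*

*Proof.* For $\zeta\in\overline{\mathbb F}_q$, let $O(\zeta)$ be the set of vanishing orders at $\zeta$ of the non-zero polynomials in the $\overline{\mathbb F}_q$-span of $H_r$. This set has $\dim H_r$ elements. By Lemma 14, more than half of them are vanishing orders of elements in the span of $\mathcal G_0$.

An element of the span of $\mathcal B(n-2dM,M/2-d)$ is a combination of polynomials
$$(X-\zeta)^i(X^q-\zeta^q)^j=(X-\zeta)^{i+jq},\qquad 0\le i<n-M.$$
If it is non-zero, its order at $\zeta$ is therefore congruent modulo $q$ to such an $i$. Multiplication by $G$ adds $n+M$ to the order if $g(\zeta)=0$, and nothing otherwise. We obtain the following vote:

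> $g(\zeta)=0$ if and only if more than half of the elements of $O(\zeta)$ have a remainder modulo $q$ that is greater than $n$.

It remains to find a short list of points to test. Take a basis of $H_r$ and form the matrix over $\mathbb F_q[X]$ whose column $i$, for $0\le i<qM/2$, contains the $i$th Hasse derivatives of the basis elements. The set $O(\zeta)$ consists of the indices of the columns at which the rank increases after substituting $X=\zeta$. Let $O$ be the corresponding set over $\mathbb F_q(X)$, and let $W\ne0$ be the maximal minor on the columns in $O$. The polynomial $W$ has degree at most $(qM/2)^2$ and can be computed in polynomial time.

Suppose that $W(\zeta)\ne0$. Then the columns in $O$ remain independent at $\zeta$. Substitution cannot raise the rank of any set of columns, so $O(\zeta)=O$. The vote thus has the same outcome at all such $\zeta$. Infinitely many of them are not roots of $g$, and so none of them is. Since $g$ is squarefree, it divides $W$.

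Factor $W$ with Berlekamp's algorithm [3], which is deterministic and takes time polynomial in $q$ and $\deg W$. For each monic irreducible factor, take the vote at a root in its residue field. The product of the distinct factors that pass is $g$. ∎

The words belonging to $g=1$ and $g=X$ differ in $(q+1)/2$ places, so the fraction $1/4$ in Theorem 15 cannot be improved. We make no such claim for the constant $5$.
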